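\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{The Haagerup property for Artin groups of extra-large type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Artin group of extra-large type has the Haagerup property, and therefore satisfies the Baum--Connes conjecture with coefficients. The proper cocycle comes from an invariant measure on non-convex trees in the Deligne complex, grown from random cutsets in its links. By a different method, we also prove that the image of the Burau representation of the four-strand braid group has the Haagerup property.
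\end{abstract}

\section{Introduction}

A countable group has the \emph{Haagerup property} if it admits a metrically proper affine isometric action on a Hilbert space or, equivalently, a proper conditionally negative definite function \cite{CCJJV}. For a group acting on a polygonal complex, both this property and Property (T) can sometimes be read from the links of vertices. A large spectral gap in the links gives Property (T) \cite{Zuk,BS}. In the other direction, Ashcroft \cite{Ash21} showed that the automorphism group of a proper CAT(0) polygonal complex has the Haagerup property if its links contain enough $\pi$-separated cutsets and these satisfy certain gluing equations. The cutsets are glued into convex trees, which form a space with measured walls in the sense of \cite{CMV}.

Artin groups are a basic class for which the Haagerup property is poorly understood. Let $S$ be a finite set, and choose a \emph{label} $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for each pair of distinct $s,t\in S$. The associated \emph{Artin group} is
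$$A=\Big\langle S\;\Big|\;\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever }m_{st}<\infty\Big\rangle .$$
Following Appel--Schupp \cite{AS}, it is of \emph{extra-large type} if every label is at least $4$. We settle the question for this class.

\begin{theoremalph}\label{thm:main}
Every Artin group of extra-large type has the Haagerup property.
\end{theoremalph}

The theorems of Higson--Kasparov \cite{HK} and Tu \cite{Tu} then apply.

\begin{coralph}\label{cor:BC}
Every Artin group of extra-large type satisfies the Baum--Connes conjecture with coefficients, and is $K$-amenable.
\end{coralph}

The usual route to the Haagerup property for an Artin group is a proper action on a CAT(0) cube complex. Right-angled Artin groups have such actions. The closest result to Theorem \ref{thm:main} is due to Haettel \cite{Hae20}, who constructed them for several families whose graph of finite labels has no triangles. Triangles with large labels obstruct cocompact cubulation, even virtually \cite{HJP,Hae21}. As far as we know, the Haagerup property was not known for any extra-large type group containing three generators with pairwise finite labels. The Baum--Connes conjecture \emph{without} coefficients was known for some large type groups \cite{CHR}, and when all labels are at least $5$ \cite{Hae22}.

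We take from \cite{Ash21} the plan of gluing cutsets into trees and putting an invariant measure on the set of all these trees. As there and in \cite{Wise}, we call the trees hypergraphs. The theorem of \cite{Ash21} does not apply here, for two reasons. The Deligne complex is not locally finite and its vertex stabilisers are infinite, so the hypergraphs have to detect motion inside a link. Moreover, the cutsets we use for this contain points at distance $2\pi/3$, so the hypergraphs are not convex and can return to a geodesic that they have crossed. We replace convexity by the statement that a path in a hypergraph always heads to within $\pi/3$ of its endpoint. This leaves boundedly many ways to return at each vertex, and a random hypergraph avoids all of them with uniformly positive probability.

For the label $3$ our cutsets have no randomness, and we do not obtain a theorem for all Artin groups of large type. The group with labels $(3,3,3)$ embeds in the braid group $\mathrm{Br}_4$ \cite{KP}, and the question for braid groups goes back to \cite[Chapter 7]{CCJJV}. A short argument of a different kind gives the following.

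\begin{theoremalph}\label{thm:burau}
The image of the reduced Burau representation of $\mathrm{Br}_4$ has the Haagerup property. Consequently, if this representation is faithful, then $\mathrm{Br}_4$, $\operatorname{Aut}(F_2)$ and the Artin group with labels $(3,3,3)$ have the Haagerup property.
\end{theoremalph}

We understand that a proof of faithfulness has been announced by Bharathram, Birman and Brendle. We have not checked it, and so we state the consequence conditionally. Nothing else in the paper depends on it.

\subsection{Structure of the paper}
Section \ref{sec:links} describes the links of the Deligne complex and their random cutsets. Section \ref{sec:paths} proves the substitute for convexity. In Section \ref{sec:hyper} we construct the measure on hypergraphs and show that they often fail to return to a geodesic. Theorem \ref{thm:main} is proved in Section \ref{sec:proper}. Section \ref{sec:burau} proves Theorem \ref{thm:burau} and is independent of the rest. We use \cite{BH} for standard facts about CAT(0) spaces.

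\section{Cutsets in the links of the Deligne complex}\label{sec:links}

Fix an Artin group $A$ of extra-large type and put $N=|S|$. We may assume that $N\geq3$, by adding generators with infinite labels. For $T\subseteq S$, the subgroup $A_T=\langle T\rangle$ is the Artin group on $T$, and $A_T\cap A_{T'}=A_{T\cap T'}$ \cite{vdL}.

\begin{definition}[\emph{The complex $X$}]
A \emph{line} is a coset $g\langle s\rangle$ with $s\in S$. A \emph{block} is a coset $gA_{\{s,t\}}$ with $s\neq t$; its label is $m_{st}$, which may be infinite. The vertices of $X$ are the elements, lines and blocks of $A$, and there is a triangle for each chain $g\in\ell\subset B$. This triangle is Euclidean, with angles $\pi/3,\pi/2,\pi/6$ at $g,\ell,B$ and with $d(g,\ell)=1$. Let $\Theta\subset X$ be the graph spanned by the lines and blocks.
\end{definition}

This is the modified Deligne complex of \cite{CD}, with a different metric and with extra blocks for the infinite labels. The components of $X-\Theta$ are the open stars of the elements. Two distinct blocks share at most one line, and two distinct lines through an element lie in a unique block.

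\textbf{We measure angles and distances in links in units of $\pi/3$}, so that a straight angle is $3$. The links are as follows.
\begin{itemize}
\item $\Lk(g)$ is the barycentric subdivision of the complete graph on $S$, with edges of length $1$. Two blocks through $g$ with no common line are at distance $4$.
\item $\Lk(\ell)$ is the complete bipartite graph on the elements of $\ell$ and the $N-1$ blocks containing $\ell$, with edges of length $3/2$.
\item $\Lk(B)$ is the graph whose vertices are the lines in $B$ and whose edges, of length $1$, are the elements of $B$. The direction from $B$ to an element is the midpoint of the corresponding edge.
\end{itemize}

\begin{definition}[\emph{Corners}]
Suppose that an edge path in $\Lk(B)$ arrives at the line $g\langle s\rangle$ along $g$ and leaves along $gs^k$. This \emph{corner} is \emph{short} if $|k|=1$ and \emph{long} if $|k|\geq2$. An edge path is \emph{long} if all its corners are long.
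\end{definition}

Whether a corner is long depends on its two elements, and not on the block in which we view it.

\subsection{Links of blocks}
Let $B=A_{\{s,t\}}$ have label $m$. If $m=\infty$, then $\Lk(B)$ is a tree. Otherwise let $\Delta=sts\cdots$, with $m$ letters. Conjugation by $\Delta$ preserves $\{s,t\}$, so right multiplication by $\Delta$ acts on $\Lk(B)$ and on the Cayley graph of $B$. We recall the familiar picture of the quotient.

\begin{lemma}\label{lem:tiling}
If $m<\infty$, then $\Lk(B)\to F:=\Lk(B)/\langle\Delta\rangle$ is a covering. The graph $F$ is the $1$-skeleton of a union of $m$-gons, glued along their sides in the pattern of the $m$-regular tree. The boundaries of these polygons are the images of the sequences of edges $g,gs,gst,\dots,g\Delta$ and $g,gt,gts,\dots,g\Delta$, and this orients the polygons coherently.
\end{lemma}
\begin{proof}
Let $Y$ be the quotient of the Cayley graph by $\langle\Delta\rangle$. The positive alternating paths of length $m$ project to circuits in $Y$. These are embedded, because exponent sum modulo $m$ is defined on $Y$. Each edge of $Y$ lies on one circuit, and each vertex lies on two. Filling the circuits with discs gives a simply connected space: a circuit represents the generator of the deck group, and the defining relation projects to a product of two circuits. Hence the graph whose vertices are the circuits and whose edges are the vertices of $Y$ is an $m$-regular tree.

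A line changes circuit at every step, so it traces a bi-infinite geodesic in this tree. In particular, $\langle\Delta\rangle$ acts freely on lines. Replace each circuit by its dual $m$-gon, whose sides are the vertices of the circuit. These glue together to give $F$. The two polygons containing the image of $g$ run along it in opposite directions, one from $g\langle s\rangle$ to $g\langle t\rangle$ and the other back.
\end{proof}

We call the vertices of $F$ \emph{cusps}, and use a bar for the projection to $F$. A corner is short exactly when it projects to a corner of a polygon. This picture is invariant under left multiplication, so we have it in every block of finite label. Part $i)$ of the next lemma is due to Appel--Schupp \cite{AS}.

\begin{lemma}\label{lem:corners}
Let $B$ be a block.
\begin{enumerate}[label=$\roman*)$]
\item The girth of $\Lk(B)$ is at least $8$.
\item Let $\gamma$ be a long path in $\Lk(B)$. Any edge path of length at most $4$ with the same endpoints passes through every vertex of $\gamma$.
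\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $m<\infty$. An embedded cycle in $F$ bounds a union of $q\geq1$ polygons, which form a subtree of the dual tree. The ends of any lift differ by $\Delta^{\pm q}$. The cycle has $m$ short corners if $q=1$. Otherwise two leaves of the subtree provide $2(m-2)\geq m$ short corners.

A non-trivial cyclically reduced closed path in $\Lk(B)$ therefore projects to a path that is not embedded. Split the projection at a repeated cusp into two closed subpaths. Each has a subpath that is an embedded cycle, and all but one of the corners of that cycle are corners of the original path. So the original path has length at least $2m\geq8$ and has at least $2(m-1)\geq6$ short corners.

Cancelling a backtrack in a closed path does not increase the number of corners that fail to be long. Hence a closed path with at most five such corners is null-homotopic. This applies to the closed path formed by the two paths in $ii)$. As $\gamma$ is reduced, it is the reduction of the other path.
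\end{proof}

\begin{lemma}\label{lem:cat}
The complex $X$ is CAT(0) and Gromov hyperbolic.
\end{lemma}
\begin{proof}
Any loop can be pushed into the graph spanned by elements and lines, where it spells a trivial word. Each defining relation is filled by the star of a block, so $X$ is simply connected. All links have girth at least $6$, that is, $2\pi$. Thus $X$ is CAT(0) by the link condition \cite[II.5]{BH}. By Lemma \ref{lem:corners}, the link condition still holds if we use hyperbolic triangles with angles $\pi/3,\pi/2,\pi/8$. So $X$ is bi-Lipschitz to a CAT($-1$) space.
\end{proof}

\subsection{Random cutsets}

\begin{definition}[\emph{Cutsets}]
A \emph{transversal} of $F$ is a set $C$ of cusps containing exactly one vertex of each polygon. A \emph{cutset} of a block of finite label is the set of all lines lying over a transversal. A \emph{cutset} of a block of infinite label is a single line.
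\end{definition}

Call two lines of $B$ \emph{apart} if their distance in $\Lk(B)$ is at least $3$, or if they are joined by a long path of length $2$. Distinct lines of a cutset are apart, since otherwise they would project to distinct vertices of one polygon.

A cutset $K$ has a \emph{height function} $h_K:B\to\Z$, defined up to a constant by
$$h_K(gs)-h_K(g)=\begin{cases}1&\text{if }g\langle s\rangle\in K,\\0&\text{otherwise,}\end{cases}$$
and likewise for $t$. This is consistent, because each side of the defining relation runs once around a polygon and so gains height $1$. The function $h_K$ is constant on each line outside $K$.

We choose a random transversal as follows. Pick a uniformly random vertex of a root polygon, and work outwards in the dual tree. On entering a polygon, do nothing if an endpoint of the entry side has been picked. Otherwise pick one of its $m-2$ new vertices uniformly. On any finite subtree of polygons containing the root, a configuration with $q$ picked cusps has probability
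\begin{equation}\label{eq:law}
m^{-1}(m-2)^{1-q}.
\end{equation}
So the law does not depend on the root, and it is invariant under $B$. Each cusp is picked with probability $1/m$.

Let $\mu_B$ be $m$ times the resulting probability measure on cutsets. For an infinite label, let $\mu_B$ be counting measure on cutsets. In both cases
\begin{equation}\label{eq:gluing}
\mu_B\{K:\ell\in K\}=1\qquad\text{for every line }\ell\subset B.
\end{equation}
These are our gluing equations. Write $\mu_{B,\ell}$ for the probability measure obtained by restricting $\mu_B$ to the cutsets containing $\ell$. Let $m_*\geq4$ be an upper bound for the finite labels.

\begin{lemma}\label{lem:miss}
Let $Z$ be a finite set of lines at distance $2$ from $\ell$ in $\Lk(B)$. Then $\mu_{B,\ell}\{K:K\cap Z=\emptyset\}\geq m_*^{-|Z|}$.
\end{lemma}
\begin{proof}
This is trivial for an infinite label. Otherwise $F$ has girth at least $4$, so the cusps of $\bar Z$ are at distance $2$ from $\bar\ell$. Root the construction at a polygon containing $\bar\ell$. In a polygon containing $\bar\ell$, no other vertex is picked.

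Any other polygon has a new vertex at distance at least $3$ from $\bar\ell$. Indeed, let $vw$ be its entry side. As $F$ has no triangles, we may assume that $d(\bar\ell,v)\geq1$ and $d(\bar\ell,w)\geq2$. The new vertex adjacent to $w$ is at distance $2$ from $v$, and every path from it to $\bar\ell$ passes through $v$ or $w$.

At most $|Z|$ polygons have a new vertex in $\bar Z$. Whatever has happened earlier, each of them avoids picking such a vertex with probability at least $1/(m-2)$.
\end{proof}

The next lemma says that height functions detect all motion inside a block. Let each of $\xi,\eta$ be an element or a line of $B$, and let $\dist(\xi,\eta)$ be the distance between these subsets in the word metric of $B$. Put
$$D(\xi,\eta)=\int_{\{K\,:\,\xi,\eta\notin K\}}\big(h_K(\eta)-h_K(\xi)\big)^2\,d\mu_B(K).$$
The condition $\xi\notin K$ is vacuous when $\xi$ is an element.

\begin{lemma}\label{lem:variance}
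There is a constant $\kappa=\kappa(A)\in(0,1]$ such that $D(\xi,\eta)\geq\kappa\dist(\xi,\eta)$.
\end{lemma}
\begin{proof}
For an infinite label, $D(\xi,\eta)$ is the sum of the squares of the syllable exponents of the shortest word from $\xi$ to $\eta$. So assume that $m<\infty$.

Choose $x\in\xi$ and $x'\in\eta$ so that the chain of polygons $P_1,\dots,P_r$ leading from the edge $\bar x$ to the edge $\bar x'$ is as short as possible. Here $r=0$ means that $\bar x=\bar x'$. Each $P_i$ has an entry side and an exit side. Call a vertex \emph{right} if it lies on the positive arc from entry to exit, and \emph{left} otherwise. Coherence of the orientations makes this independent of the polygon. Each $P_i$ has vertices of both kinds. Let $I(v)=\{i:v\in P_i\}$, which is an interval. Put $k_v=|I(v)|$ if $v$ is right, and $k_v=0$ if $v$ is left.

Following the positive arcs from $x$ leads to $x'\Delta^{-j}$ for some $j\in\Z$. Hence $\dist(\xi,\eta)\leq m(r+|j|)$, and
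$$h_K(x')-h_K(x)=j+U,\qquad\text{where }U=\sum_{v\in C}k_v\in[0,r].$$
Let $\mathcal E$ be the event that $\xi,\eta\notin K$. It has probability at least $1-2/m\geq1/2$, so $D(\xi,\eta)\geq(|j|-r)^2$ when $|j|\geq r$. It therefore suffices to bound $\E[(j+U)^2\mathbf 1_{\mathcal E}]$ below by a positive multiple of $r$.

Suppose that $r=1$. By minimality, a cusp $\bar\xi$ is not on the exit side, a cusp $\bar\eta$ is not on the entry side, and if both are cusps then they are distinct and non-adjacent. So $P_1$ has a left vertex and a right vertex other than $\bar\xi,\bar\eta$. Thus each of $U=0$ and $U=1$ occurs within $\mathcal E$ with probability at least $1/m$, which is enough.

Suppose that $r\geq2$. We first remove $\mathcal E$. If $\eta$ is a line, then $\bar\eta$ lies in $P_r$ only. Since $m\geq4$, there is another vertex $v$ that lies in $P_r$ only. Either side of $P_r$ at $\bar\eta$ can serve as $\bar x'$. One choice makes $\bar\eta$ left and the other makes it right, and no other vertex is affected. So we may assume that $x'$ was chosen with $k_{\bar\eta}=k_v$. Exchanging $\bar\eta$ and $v$ then preserves $U$, and by \eqref{eq:law} it preserves the law of $C$ on the chain. We do the same at the other end. Every orbit of these two commuting exchanges meets $\mathcal E$, so
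$$\E[(j+U)^2\mathbf 1_{\mathcal E}]\geq\tfrac14\E[(j+U)^2]\geq\tfrac14\operatorname{Var}(U).$$

Root the construction at $P_1$, and let $V_i$ be the set of vertices that first appear in $P_i$. Choose real numbers $\lambda_r,\dots,\lambda_1$, in this order, so that the numbers $e_v=k_v-\sum_{i\in I(v)}\lambda_i$ sum to zero over each $V_i$. As $C$ meets each polygon once,
$$U=\sum_i\lambda_i+\sum_i\ \sum_{v\in V_i\cap C}e_v .$$
The inner sums are martingale differences, and each has at most one term. Therefore $\operatorname{Var}(U)=\frac1m\sum_ve_v^2$.

If $P_i$ has $l_i$ left vertices and $r_i$ right vertices, then
$$\sum_v|e_v|\geq\sum_{v\text{ right}}e_v-\sum_{v\text{ left}}e_v=\sum_i\big(l_i\lambda_i+r_i(1-\lambda_i)\big).$$
If $I(v)=\{i\}$ for some $v$, then $\lambda_i=k_v-e_v$ with $k_v\in\{0,1\}$, and the $i$th term is at least $1-m|e_v|$. Otherwise $P_i$ is a square with opposite entry and exit sides, and the $i$th term is $2$. Hence $(m+1)\sum_v|e_v|\geq r$. There are at most $mr$ vertices, so Cauchy--Schwarz gives $\operatorname{Var}(U)\geq r/(m^2(m+1)^2)$.
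\end{proof}

\section{Admissible paths and a substitute for convexity}\label{sec:paths}

For a point $y\in X$, which will be clear from the context, write $a_p(q)\in[0,3]$ for the angle at $p$ between $q$ and $y$. Comparison with the Euclidean plane shows that, for distinct $p,q,y$,
\begin{equation}\label{eq:sum}
a_p(q)+a_q(p)<3,\quad\text{unless these two angles are }0\text{ and }3.
\end{equation}
If distinct blocks $B,B'$ share a line $\ell$, then the geodesic $[B,B']$ is the edge path $B,\ell,B'$. It has length $2\sqrt3$, and $a_B(B')=a_B(\ell)$. When $0<a_B(\ell)<3$, there is a unique geodesic in $\Lk(B)$ from $\ell$ to the direction of $y$. Its first edge is an element of $\ell$, which we call the \emph{page of $y$ at $(B,\ell)$}. We will often use that reduced paths of length less than $4$ in $\Lk(B)$ are the unique geodesics between their ends.

\begin{lemma}\label{lem:page}
Let distinct blocks $B,B'$ share a line $\ell$, and let $y\neq B,B'$. If $0<a_B(\ell)<3$, then $0<a_{B'}(\ell)<3$, and $y$ has the same page at $(B,\ell)$ and at $(B',\ell)$.
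\end{lemma}
\begin{proof}
Suppose that for some $p\in(B,B']$ the geodesic $[p,y]$ starts along an edge of $\Theta$ incident to $\ell$. It then stays in the union of these edges until it ends or reaches a block. If it reaches $B$, then $a_B(\ell)=3$, and otherwise $a_B(\ell)=0$. So this does not happen. In particular $a_{B'}(\ell)>0$, and $a_{B'}(\ell)<3$ by \eqref{eq:sum}.

For $g\in\ell$, let $T_g$ be the flat isosceles triangle with base $[B,B']$ and apex $g$. Say that $g$ \emph{descends} at $p\in(B,B')$ if the perpendicular to the base at $p$ in $T_g$ contains a point closer to $y$ than $p$ is. This is an open condition on $p$. Some element descends at $p$, by the previous paragraph and the first variation formula. At most one does, because two such perpendiculars form a geodesic and $d(\cdot,y)$ is convex. So the same element $g$ descends at every $p$.

Let $g'\neq g$ be an element of $\ell$, and consider the segment in $T_{g'}$ that leaves $B$ at a small angle $\theta$ to the base. Each of its points is at least as far from $y$ as the foot of that point on the base. Let $\alpha$ and $\alpha'$ be the angles that $[B,y]$ makes with the base and with this segment. In radians, first variation gives $\cos\alpha'\leq\cos\alpha\cos\theta$. If $g'$ were the page at $(B,\ell)$, we would have $\alpha'=\alpha-\theta$, which violates this inequality. So the page is $g$, and the same argument applies at $B'$.
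\end{proof}

\begin{definition}[\emph{Admissible paths}]
An edge path $B_0,c_1,B_1,\dots,c_n,B_n$ in $\Theta$, with $n\geq1$, is \emph{admissible} if consecutive blocks $B_{i-1},B_i$ are distinct, and the lines $c_i,c_{i+1}$ are apart in $B_i$ for $0<i<n$. Let $y\in(B_{n-1},B_n]$ be different from $B_0,\dots,B_{n-1}$. The path \emph{heads for $y$} if $a_{B_i}(c_{i+1})\leq1$ for $0\leq i<n$.
\end{definition}

If the path heads for $y$, then the triangle inequality gives
\begin{equation}\label{eq:back}
a_{B_i}(c_i)\geq1\qquad\text{for }0<i<n.
\end{equation}
An admissible path can wind around a nearby block for an arbitrarily long time. When it does so, it traces a long path in the link of that block.

\begin{lemma}\label{lem:wind}
Suppose that an admissible path $B_0,c_1,\dots,B_n$ heads for $y$. Let $B'\neq B_0,y$ be a block that shares a line $u\neq c_1$ with $B_0$, and suppose that $a_{B'}(u)\geq2$. Then $u$ meets $c_1$ in an element $g$, and there is a long path in $\Lk(B')$ that leaves $u$ along $g$ and ends at a line $u'$ with $a_{B'}(u')<2$.
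\end{lemma}
\begin{proof}
We use induction on $n$. By \eqref{eq:sum} we have $a_{B_0}(u)<1$. So $u$ and $c_1$ are at distance less than $2$ in $\Lk(B_0)$, and they meet in an element $g$. Also $n\geq2$, since otherwise the direction of $y$ at $B_0$ would be $c_1$.

The blocks $B_1$ and $B'$ both contain $g$, and they are distinct because only $B_0$ contains both $u$ and $c_1$. We have $a_{B'}(g)\geq3/2$, and $a_{B_1}(g)\geq1/2$ by \eqref{eq:back}. Hence $a_g(B')<3/2$ and $a_g(B_1)<5/2$. So $B_1$ and $B'$ are at distance less than $4$ in $\Lk(g)$, and they share a line $u_1$ through $g$. This line is neither $u$ nor $c_1$, so $g$ is an edge from $u$ to $u_1$ in $\Lk(B')$. If $a_{B'}(u_1)<2$, we are done.

Otherwise, note that $u_1\neq c_2$, because $u_1$ is adjacent to $c_1$ in $\Lk(B_1)$. Apply induction to the path starting at $B_1$. It shows that $u_1$ meets $c_2$ in an element $g_1$, and provides a long path leaving $u_1$ along $g_1$. The corner formed by $g$ and $g_1$ is long, since $c_1$ and $c_2$ are apart. So we may prefix that path with the edge $g$.
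\end{proof}

\begin{lemma}\label{lem:head}
Let $B_0,c_1,\dots,B_n$ be an admissible path. Then:
\begin{enumerate}[label=$\roman*)$]
\item the path is embedded;
\item it heads for every point $y\in(B_{n-1},B_n]$; and
\item $B_0$ and $B_n$ share no line other than, possibly, $c_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first prove $ii)$ when $y$ is not a vertex, by induction on $n$. The case $n=1$ is trivial. Assume that the path starting at $B_1$ heads for $y$, and suppose for a contradiction that $a_{B_0}(c_1)>1$. Since $a_{B_1}(c_1)\geq1$, both of these angles are less than $2$ by \eqref{eq:sum}. As $a_{B_1}(c_2)\leq1$, the lines $c_1$ and $c_2$ are at distance $2$. Let $c_1,g,u,g',c_2$ be the long path joining them in $\Lk(B_1)$. The direction of $y$ at $B_1$ lies on the edge $g'$ and is not $c_2$.

The page of $y$ at $(B_1,c_1)$ is thus $g$. By Lemma \ref{lem:page}, so is its page at $(B_0,c_1)$. Let $x$ be the other line of $B_0$ through $g$. Then $0<a_{B_0}(x)<1$, and the page at $(B_0,x)$ is not $g$. Let $B'$ be the block containing $x$ and $u$, and let $\eta$ be the direction of $y$ at $B'$. By Lemma \ref{lem:page} again, $0<a_{B'}(x)<3$ and the page at $(B',x)$ is not $g$. Consequently the geodesic from $u$ to $\eta$ in $\Lk(B')$ starts by crossing $g$.

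If the direction of $y$ at $B_1$ is not $u$, then the page at $(B_1,u)$ is $g'$, which contradicts Lemma \ref{lem:page}. So $[B_1,y]$ starts along the edge to $u$. It must continue through $B'$, since otherwise $\eta=u$. Hence $a_{B'}(u)=3$. Lemma \ref{lem:wind}, applied to the path starting at $B_1$, gives a long path that leaves $u$ along $g'$ and ends at a line $u'$ with $a_{B'}(u')<2$. Prefixing it with $g$ gives a long path from $x$ to $u'$ that passes through $u$. On the other hand, the geodesics from $x$ to $\eta$ and from $\eta$ to $u'$ avoid $u$ and have total length less than $5$. They reduce to an edge path of length at most $4$ that avoids $u$. This contradicts Lemma \ref{lem:corners}.

If $i)$ fails, then some admissible path has $B_n=B_0$. Indeed, if a line is repeated but no block is, we can cut the path at the second occurrence and then step to the block that preceded the first. Now let $y$ tend to $B_n=B_0$ along the last edge. Then $a_{B_1}(c_1)$ tends to $0$, contrary to \eqref{eq:back}. This proves $i)$, and the remaining cases of $ii)$ follow by continuity.

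We prove $iii)$ by induction on $n$; again $n=1$ is trivial. Let $n\geq2$ and $y=B_n$, and suppose that $B_0$ and $B_n$ share a line $u\neq c_1$. By $ii)$, the lines $u$ and $c_1$ meet in an element $g$. If $B_1$ and $B_n$ have no common line, then $[B_1,B_n]$ passes through $g$, and $a_{B_1}(c_1)=1/2$ contradicts \eqref{eq:back}. So they share a line $u_1$ through $g$. It is not $c_1$, as $B_n\neq B_0$. It is therefore adjacent to $c_1$ in $\Lk(B_1)$, and so it is not $c_2$. This contradicts the inductive hypothesis.
\end{proof}

\begin{definition}[\emph{Dangerous lines}]
Let $\sigma$ be a geodesic segment in $X$. A line $c\subset B$ is \emph{dangerous at $B$} for $\sigma$ if some admissible path beginning with $B,c$ contains a point of $\sigma-\{B\}$.
\end{definition}

\begin{lemma}\label{lem:danger}
For every geodesic segment $\sigma$ and every block $B$, at most $M:=5+50N$ lines are dangerous at $B$.
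\end{lemma}
\begin{proof}
For a block $B'$, let $V(B')$ be the set of lines within distance $1/2$ in $\Lk(B')$ of the direction of some point of $\sigma-\{B'\}$. We claim that $|V(B')|\leq5$. If $B'\in\sigma$, there are at most two such directions. Otherwise they trace a path of length at most $3$. Indeed, by Alexandrov's lemma \cite[I.2.16]{BH}, the comparison angles at $B'$ of the pieces of any subdivision of $\sigma$ sum to at most the comparison angle of $\sigma$. Such a path contains at most four midpoints of edges, and the claim follows.

Let $B=B_0,c_1,\dots,B_n$ be admissible, with a point $y\in\sigma\cap(B_{n-1},B_n]$, and suppose that $c_1\notin V(B)$. By Lemma \ref{lem:head} we have $1/2<a_{B}(c_1)\leq1$. So $n\geq2$, and the direction of $y$ at $B$ lies on an edge $g$ from $c_1$ to a line $u\in V(B)$. By \eqref{eq:back} and Lemma \ref{lem:page}, the geodesic in $\Lk(B_1)$ from $c_1$ to the direction of $y$ starts by crossing the whole of $g$. Let $x$ be the other end of this edge, and let $B'$ be the block containing $x$ and $u$. By Lemma \ref{lem:head} $iii)$, we have $y\neq B'$. Let $\eta$ be the direction of $y$ at $B'$, and choose $v\in V(B')$ within distance $1/2$ of $\eta$.

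We have $a_{B'}(u)\geq1$. This is clear if $a_{B'}(x)$ is $0$ or $3$. Otherwise the page at $(B',x)$ equals the page at $(B_1,x)$, which is not $g$, and so $d(u,\eta)=1+a_{B'}(x)$. We now claim:
\begin{itemize}
\item[$(*)$] there is a long path in $\Lk(B')$ that leaves $u$ along $g$, and whose end is joined to $v$ by a path of length at most $2$ avoiding $u$.
\end{itemize}
If $a_{B'}(u)=3$, take the path given by Lemma \ref{lem:wind}. Its end is within distance $2$ of $v$, whereas $d(u,v)\geq3$. If $1\leq a_{B'}(u)<3$, then by Lemma \ref{lem:page} the page at $(B',u)$ equals the page at $(B,u)$, which is $g$. The geodesic from $u$ to $v$ then starts with $g$ and has length at most $3$, so the single edge $g$ will do.

Fix $u$, $B'$ and $v$. If two elements of $u$ satisfying $(*)$ formed a long corner, their two paths would combine into a long path through $u$, contradicting Lemma \ref{lem:corners} $ii)$. So at most two elements satisfy $(*)$. There are at most $5\cdot N\cdot5$ triples $(u,B',v)$, and $u$ and $g$ determine $c_1$.
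\end{proof}

\section{Random hypergraphs}\label{sec:hyper}

\subsection{Hypergraphs and their height functions}

\begin{definition}[\emph{Hypergraphs}]
Start with a line $\ell$. Attach to it every block $B$ containing it, and choose in each a cutset $K_B\ni\ell$. Attach to $B$ the other lines $c\in K_B$. Attach to each such $c$ the other blocks containing it, choose in each a cutset containing $c$, and continue. This gives a tree with a map to $\Theta$, whose image $W$ is a \emph{hypergraph}.
\end{definition}

Every geodesic of this tree between two blocks is an admissible path, and any two vertices lie on such a geodesic. By Lemma \ref{lem:head}, the tree embeds. In particular, the lines of $W$ in a block $B$ form the cutset $K_B$ if $B\in W$, and there are none if $B\notin W$.

Every defining relation of $A$ lies in a block. Hence there is a unique function $H_W:A\to\Z$ such that $H_W(1)=0$ and, for $g\in A$ and $s\in S$,
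$$H_W(gs)-H_W(g)=\begin{cases}1&\text{if }g\langle s\rangle\in W,\\0&\text{otherwise.}\end{cases}$$
It is constant on each line or block that is not in $W$. It therefore extends to a locally constant function on $X-W$, equal to $H_W(g)$ on the open star of $g$.

\subsection{The measure on the space of hypergraphs}
A hypergraph is determined by its set of lines, so the set $\mathcal W$ of hypergraphs inherits a $\sigma$-algebra from $\{0,1\}^{\{\text{lines}\}}$. Let $\Prob_\ell$ be the law of the hypergraph grown from $\ell$, where a block $B$ entered through the line $c$ chooses its cutset independently according to $\mu_{B,c}$.

\begin{lemma}\label{lem:measure}
There is an $A$-invariant $\sigma$-finite measure $\nu$ on $\mathcal W$ whose restriction to $\{W:\ell\in W\}$ is $\Prob_\ell$ for every line $\ell$.
\end{lemma}
\begin{proof}
These countably many sets cover $\mathcal W$, and the family $(\Prob_\ell)$ is equivariant. So it suffices to check that $\Prob_\ell$ and $\Prob_{\ell'}$ agree on the hypergraphs containing both $\ell$ and $\ell'$. Partition these according to the path $\ell=c_0,B_1,c_1,\dots,B_k,c_k=\ell'$ in $W$. By \eqref{eq:gluing}, the two measures have the same description on each part. We take the product over $i$ of the restrictions of $\mu_{B_i}$ to the cutsets containing $c_{i-1}$ and $c_i$, and then grow all remaining branches independently.
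\end{proof}

Define $b(g):\mathcal W\to\Z$ by $b(g)(W)=H_W(g)$. Then
$$b(gg')(W)=b(g)(W)+b(g')(g^{-1}W).$$
For $s\in S$, the function $b(s)$ is the indicator of a set of measure $1$. So $b$ is a cocycle for the representation of $A$ on $L^2(\mathcal W,\nu)$. We will prove that it is proper.

\subsection{Avoiding a geodesic}
Let $p\in\Theta$. If $p$ is a block, a \emph{germ} at $p$ is a cutset of $p$, and the \emph{edges} of the germ join $p$ to the lines of that cutset. Otherwise $p$ is a line $\ell$, or lies in an open edge at a line $\ell$. There is then just one germ at $p$, whose edges are all the edges of $\Theta$ at $\ell$.

The restriction of $\nu$ to the hypergraphs through $p$ is obtained by choosing a germ and then growing it randomly as above. The germ is chosen according to $\mu_p$ if $p$ is a block, and has mass $1$ otherwise.

\begin{lemma}\label{lem:avoid}
For every $R>0$ there is $\epsilon(R)>0$ with the following property. Let $\sigma$ be a geodesic segment, let $p\in\sigma\cap\Theta$, and fix a germ at $p$ such that:
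\begin{enumerate}[label=$\roman*)$]
\item $\sigma$ does not leave $p$ along an edge of the germ; and
\item if a geodesic $[p,z]$ starts along an edge of the germ, and $d(z,y)\leq d(p,y)$ for some $y\in\sigma$, then $d(p,z)\leq R$.
\end{enumerate}
Then the random hypergraph $W$ grown from this germ satisfies $W\cap\sigma=\{p\}$ with probability at least $\epsilon(R)$.
\end{lemma}
\begin{proof}
Call a block $B\neq p$ of $W$ \emph{active} if the path in $W$ from $p$ to $B$ has length at most $R+4$ and leaves every earlier block on it, including $p$ if $p$ is a block, through a dangerous line. By Lemma \ref{lem:danger}, the number of active blocks is at most a constant $q=q(R,N)$. Call an active block \emph{safe} if its cutset contains no dangerous line at distance $2$ from the line through which it was entered.

Whether a block is active is decided before its cutset is chosen. Reveal the cutsets of the active blocks one at a time, working outwards. By Lemmas \ref{lem:miss} and \ref{lem:danger}, each block is safe with conditional probability at least $m_*^{-M}$. So all active blocks are safe with probability at least $\epsilon(R):=m_*^{-Mq}$.

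Suppose that this happens, and that some point $y\neq p$ lies in $W\cap\sigma$. Let $\omega$ be the path in $W$ from $p$ to $y$. Every line through which it leaves a block is dangerous there. By $i)$ and uniqueness of geodesics, $\omega$ is not a geodesic of $X$. The first point at which it fails to be locally geodesic is a block $B$, where its entry and exit lines are at distance $2$.

Let $B^-$ be the last block strictly between $p$ and $B$ on $\omega$, if there is one. The path $\omega$ is straight at $B^-$, so Lemma \ref{lem:head} gives $a_{B^-}(p)\geq2$. This angle is obtuse, so $d(B^-,y)\leq d(p,y)$, and hence $d(p,B^-)\leq R$ by $ii)$. Whether or not $B^-$ exists, the part of $\omega$ from $p$ to $B$ has length at most $R+2\sqrt3$. Thus $B$ is active but not safe, which is a contradiction.
\end{proof}

There are two situations in which we can verify the hypotheses.

\begin{lemma}\label{lem:radius}
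Condition $ii)$ of Lemma \ref{lem:avoid} holds with $R=2L$ if $\sigma$ has length at most $L$. There is also a constant $R_0=R_0(A)$ such that both conditions hold with $R=R_0$ whenever every direction of $\sigma$ at $p$ makes an angle of at least $1/2$ with the edges of the germ.
\end{lemma}
\begin{proof}
The first statement is the triangle inequality. For the second, let $d(z,y)\leq d(p,y)$. The Gromov product of $z$ and $y$ at $p$ is then at least $t=d(p,z)/2$. By Lemma \ref{lem:cat}, the points of $[p,z]$ and $[p,y]$ at distance $t$ from $p$ lie within a constant $\delta$ of each other. By the CAT(0) inequality, they are at least $2t\sin(\pi/12)$ apart. So we can take $R_0=\delta/\sin(\pi/12)$.
\end{proof}

\section{The Haagerup property for Artin groups}\label{sec:proper}

For $g\in A-\{1\}$, let $\sigma_g$ be the geodesic in $X$ from $1$ to $g$. It is a finite concatenation of \emph{pieces} of two kinds. A \emph{chord} is the closure of a component of $\sigma_g-\Theta$; it is \emph{carried} by the element in whose star it lies. Every other piece is a segment $B,\ell,B'$ of $\Theta$, and is \emph{carried} by $\ell$. Each piece has length at most $4$. We call the common endpoints of consecutive pieces \emph{junctions}.

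\begin{definition}[\emph{Good junctions}]
A junction $p$ is \emph{good} if either:
\begin{enumerate}[label=$\alph*)$]
\item $p$ is not a block, and both directions of $\sigma_g$ at $p$ make an angle of at least $1/2$ with $\Theta$; or
\item $p$ is a block, and each direction of $\sigma_g$ at $p$ points to a line or to an element of $p$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
Among any three consecutive junctions, at least one is good.
\end{lemma}
\begin{proof}
At a junction that is not a block, the two directions are at distance $3$ in the link. So they point into the stars of two distinct elements of one line, and they make the same angle with $\Theta$. It is therefore enough to check $a)$ on one side.

Consider a chord with both ends in $\Theta$, carried by an element $x$. Suppose that it misses $x$. It then subtends less than a straight angle at $x$, and so it unfolds to a chord of the equilateral triangle made from six copies of our model triangle. The corners of this equilateral triangle correspond to blocks, and its sides to $\Theta$. The chord cuts off a triangle in which the angles at the two ends of the chord sum to $2$. One of these angles lies in $[1,2)$. The corresponding end is not a corner, so it satisfies $a)$.

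If instead the chord passes through $x$, then it meets $\Theta$ at an angle of at least $1/2$ at each end. So each end either satisfies $a)$, or is a block at which the chord points to $x$. A piece contained in $\Theta$ ends at blocks, where it points to a line. Hence, if none of three consecutive junctions satisfies $a)$, then the middle one satisfies $b)$.
\end{proof}

\begin{lemma}\label{lem:linear}
If $\sigma_g$ has $k$ junctions, then $\|b(g)\|^2\geq\kappa\,\epsilon(R_0)\lfloor k/3\rfloor$.
\end{lemma}
\begin{proof}
For a good junction $p$, let $\mathcal W_p=\{W:W\cap\sigma_g=\{p\}\}$. These sets are pairwise disjoint. For $W\in\mathcal W_p$, the number $H_W(g)$ is the jump of $H_W$ along $\sigma_g$ at $p$. By Lemma \ref{lem:good}, it suffices to show that
$$\int_{\mathcal W_p}H_W(g)^2\,d\nu(W)\geq\kappa\,\epsilon(R_0).$$

In case $a)$, the geodesic passes at $p$ from the star of some $x$ to the star of $xs^j$, with $j\neq0$. The jump is $j$, and $\nu(\mathcal W_p)\geq\epsilon(R_0)$ by Lemmas \ref{lem:avoid} and \ref{lem:radius}.

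In case $b)$, let $\xi$ and $\eta$ be the lines or elements to which the two directions point. They are at distance at least $3$ in $\Lk(p)$, so $\dist(\xi,\eta)\geq1$. Lemmas \ref{lem:avoid} and \ref{lem:radius} apply to every cutset $K$ with $\xi,\eta\notin K$, and the jump is then $\pm(h_K(\eta)-h_K(\xi))$. So the integral is at least $\epsilon(R_0)D(\xi,\eta)$, and Lemma \ref{lem:variance} finishes the proof.
\end{proof}

Bounded subsets of $X$ can contain infinitely many elements, so one more argument is needed.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\rho>0$. We must show that $G_\rho=\{g\in A-\{1\}:\|b(g)\|\leq\rho\}$ is finite. By Lemma \ref{lem:linear}, the geodesics $\sigma_g$ with $g\in G_\rho$ have boundedly many pieces. In particular, their lengths are bounded by some $L$.

Let $p$ be a junction of one of these geodesics, and let $\eta$ be the element or line carrying the next piece. We apply Lemma \ref{lem:avoid} to the segment $[p,g]$, with $R=2L$.

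Suppose first that $p$ is a block $B$, and fix $x\in B$. The lemma applies to every cutset $K$ with $\eta\notin K$. If $W\cap[p,g]=\{p\}$, then $H_W(g)-H_W(x)=h_K(\eta)-h_K(x)$. By Lemma \ref{lem:variance},
$$(\rho+\|b(x)\|)^2\geq\|b(g)-b(x)\|^2\geq\epsilon(2L)\,D(x,\eta)\geq\kappa\,\epsilon(2L)\dist(x,\eta).$$
So, for a given block $B$, there are only finitely many possibilities for $\eta$.

Suppose next that $p$ is a line $\ell=x\langle s\rangle$, or lies in an open edge of $\Theta$ at $\ell$. Then $\eta=xs^j$ for some $j$, and in the same way
$$(\rho+\|b(x)\|)^2\geq\epsilon(2L)\,j^2 .$$
So, for a given line $\ell$, there are again only finitely many possibilities for $\eta$, wherever $p$ lies.

The pieces with a given carrier end in finitely many cells of $\Theta$. Thus, as $g$ ranges over $G_\rho$, each carrier can be followed by only finitely many others. The first carrier of $\sigma_g$ is $1$, the last is $g$, and the number of pieces is bounded. Hence $G_\rho$ is finite, and the affine action of $A$ on $L^2(\mathcal W,\nu)$ defined by $b$ is metrically proper.
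\end{proof}

Corollary \ref{cor:BC} follows, since a countable group with the Haagerup property satisfies the Baum--Connes conjecture with coefficients \cite{HK} and is $K$-amenable \cite{Tu}.

\section{The four-strand braid group}\label{sec:burau}

For a matrix $g$ over $\Z[q^{\pm1}]$, let $g^*$ be its transpose with $q$ replaced by $q^{-1}$. We write $g(z)$ for its value at a point $z$ of the unit circle $\mathbb T$, and give $\mathbb T$ its Haar probability measure.

\begin{lemma}\label{lem:unitary}
Let $J=J^*$ be a $3\times3$ matrix over $\Z[q^{\pm1}]$ such that $J(z)$ is positive definite for some $z\in\mathbb T$. Then
$$G=\{g\in GL_3(\Z[q^{\pm1}]):g^*Jg=J\}$$
has the Haagerup property.
\end{lemma}

The proof adds up contributions from many specialisations and uses integrality to obtain properness, in the spirit of \cite{GHW}. Where $J$ is indefinite we use the complex hyperbolic plane. Where it is definite we use the Maurer--Cartan cocycle of a gauge group, as in \cite{AH}.

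\begin{proof}
The Laurent polynomial $\det J$ is non-zero. Away from its zeros, diagonalise $J(z)$ to write
$$J(z)=\pm Q(z)^*E(z)Q(z),$$
where $E(z)$ is either the identity or $\operatorname{diag}(1,1,-1)$, and $Q$ is measurable. On a closed arc $I$ of positive measure $|I|$ where $J$ is positive definite, take $Q=J^{1/2}$, which is smooth. The product $\|Q(z)\|\|Q(z)^{-1}\|$ is at most a constant times $|\det J(z)|^{-1/2}$, so its logarithm is integrable. Put $u_g(z)=Q(z)g(z)Q(z)^{-1}$. For each $z$, this defines a homomorphism from $G$ to $U(3)$ or to $U(2,1)$.

The function $u\mapsto\log|u_{33}|$ is conditionally negative definite on $U(2,1)$; see \cite{FH} and \cite[Section 2.11]{BHV}. By the Cartan decomposition, $1\leq|u_{33}|\leq\|u\|\leq2|u_{33}|$. Hence
$$\psi_1(g)=\int_{\{z\,:\,J(z)\text{ indefinite}\}}\log|u_g(z)_{33}|\,dz$$
is finite and conditionally negative definite, and there is a constant $C$ such that
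\begin{equation}\label{eq:mahler}
\int_{\mathbb T}\log^+\|g(z)\|\,dz\leq\psi_1(g)+C\qquad\text{for all }g\in G.
\end{equation}

The group $G$ acts unitarily on $L^2(I;M_3(\mathbb C))$, with the Hilbert--Schmidt norm, by pointwise conjugation by $u_g$. The map $g\mapsto\dot u_gu_g^{-1}$ is a cocycle for this action, where the dot denotes the derivative along $I$. So
$$\psi_2(g)=\int_I\|\dot u_g(z)\|_{HS}^2\,dz$$
is conditionally negative definite.

Suppose that $\psi_1+\psi_2\leq\rho$ on an infinite subset of $G$. The corresponding maps $u_g:I\to U(3)$ are equicontinuous. By the Arzel\`a--Ascoli theorem, for every $\delta\in(0,1)$ this subset contains distinct elements $g,g'$ with $\|g(z)-g'(z)\|\leq\delta$ on $I$. Let $f$ be a non-zero entry of $g-g'$. Its leading coefficient is a non-zero integer, so Jensen's formula and \eqref{eq:mahler} give
$$0\leq\int_{\mathbb T}\log|f(z)|\,dz\leq|I|\log\delta+\log2+2(\rho+C).$$
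This is false for small $\delta$. Therefore $\psi_1+\psi_2$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:burau}]
Let
$$J=\begin{pmatrix}q+q^{-1}&-1&0\\-1&q+q^{-1}&-1\\0&-1&q+q^{-1}\end{pmatrix}.$$
After a diagonal change of basis, the reduced Burau representation with parameter $q^2$ sends the $i$th standard generator to the map $v\mapsto v-q\,(e_i^*Jv)\,e_i$. These maps preserve $J$, as observed by Squier \cite{Squ}. Since $J(1)$ is positive definite, Lemma \ref{lem:unitary} proves the first statement.

Now suppose that the representation is faithful. Then every subgroup of $\mathrm{Br}_4$ has the Haagerup property, including the Artin group with labels $(3,3,3)$ \cite{KP}. The quotient of $\mathrm{Br}_4$ by its centre has index two in $\operatorname{Aut}(F_2)$ \cite{DFG}, and it contains the commutator subgroup of $\mathrm{Br}_4$ with finite index. The Haagerup property passes to finite index overgroups \cite[Section 6.1]{CCJJV}, which completes the proof.
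\end{proof}

\end{document}
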